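# Two-dimensional gravity water waves with non-localized data: existence beyond the $\varepsilon^{-8}$ time scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider gravity water waves in infinite depth, with a one-dimensional free surface. We prove that data of size $\varepsilon$ in an unweighted Sobolev space $H^s$ give solutions that stay of size $\varepsilon$ in the same space for a time $\varepsilon^{-10+O(1/s)}$. The energy spectrum is asymptotically constant during this time. The best previous lifespan was essentially $\varepsilon^{-6}$. For large $s$, our result proves the Ifrim–Tataru $\varepsilon^{-8}$ conjecture for this system and shows that the conjectured time scale is not optimal for it.

## 1. Introduction

Let $\eta(t,x)$, $x\in\mathbb R$, be the surface elevation, $\psi$ the trace of the velocity potential, and $G(\eta)$ the Dirichlet–Neumann operator of $\{y<\eta\}$. The equations are
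$$
\eta_t=G(\eta)\psi,\qquad \psi_t=-\eta-\tfrac12\psi_x^2+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}. \tag{1.1}
$$
With $T_b$ denoting Bony's paraproduct, set
$$
\Lambda=|D|^{1/2},\quad u=\eta+i\Lambda\psi,\quad B=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\quad V=\psi_x-B\eta_x,\quad \varphi=\psi-T_B\eta .
$$
We use the usual measure of Sobolev size,
$$
\|(\eta,\psi)\|_s=\|\eta\|_{H^s}+\|\Lambda\psi\|_{H^{s-1/2}}+\|\Lambda\varphi\|_{H^s}.
$$
For small data it is at most $C\|u\|_{H^{s+1/2}}$.

**Theorem 1.** There are absolute constants $s_0,C_0$ with the following property. For each integer $s\ge s_0$ there are $\varepsilon_s,C_s>0$ such that, if $\|(\eta_0,\psi_0)\|_s\le\varepsilon\le\varepsilon_s$, then the solution of (1.1) exists and satisfies
$$
\|(\eta,\psi)(t)\|_s\le C_s\varepsilon\qquad\text{for } |t|\le \varepsilon^{-10+C_0/s}.
$$
On the same interval, for every $\phi\in C_c^\infty(\mathbb R\setminus\{0\})$,
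$$
\Big|\int\phi(\xi)\big(|\hat u(t,\xi)|^2-|\hat u(0,\xi)|^2\big)\,d\xi\Big|\le C_{s,\phi}\,\varepsilon^{2+400/s}. \tag{1.2}
$$

For example, a wave train $u_0=hA(hx)e^{ix}$ with $A$ Schwartz has size $h^{1/2}$. It therefore lives for a time $h^{-5+o(1)}$. The time scale of its nonlinear Schrödinger approximation is $h^{-2}$ [18].

### Previous results

Alazard, Burq and Zuily [1] developed the local Cauchy theory for water waves without decay at infinity. Global solutions of (1.1) are known for small, spatially localized data [3, 15, 16], following [19]. For data that are only small in a Sobolev space, the known lifespans are as follows.

| Lifespan | Source |
|---|---|
| $\varepsilon^{-2}$ | cubic energy estimates [2, 11, 19] |
| $\varepsilon^{-3}$ | Wu [20]; Berti–Feola–Pusateri [6] on the torus |
| $\varepsilon^{-4}$ | Zheng [21] |
| essentially $\varepsilon^{-6}$ | Deng–Ionescu–Pusateri [10] |

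Ifrim and Tataru [14] conjectured a lifespan $\varepsilon^{-8}$ for one-dimensional dispersive flows with cubic conservative nonlinearities. They proved this for a class of Schrödinger equations, and conjectured that it is generically sharp in that class. Ifrim, Pineau and Tataru [12] recently proved global existence without localization for gravity waves in fluid dimension at least three. They identify the $\varepsilon^{-8}$ conjecture as the corresponding problem for (1.1), whose Schrödinger approximation is focusing, and leave it to future work.

Theorem 1 concerns smooth data of finite energy. We do not claim global existence, or that the exponent $10$ is optimal.

### The idea

An envelope soliton with $L^2$ norm $\varepsilon$ has amplitude $\varepsilon^2$ and width $\varepsilon^{-2}$. A sextic error in an energy identity then has size $\varepsilon^{10}$, so it can change the energy in time $\varepsilon^{-8}$. We show that, after a Hamiltonian normal form, the sextic self-interaction errors vanish on plane waves. They therefore contain a derivative of the envelope, which gains $\varepsilon^2$. A Morawetz identity and the Gagliardo–Nirenberg inequality give this gain for arbitrary solutions.

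This argument controls frequencies up to a small negative power of $\varepsilon$. Higher frequencies travel slowly, so the main part of the solution passes through them. We control them by a quasilinear energy estimate weighted by the cumulative momentum.

Corrected density–flux identities and bilinear estimates uniform under translation come from Ifrim–Tataru [13, 14], building on [7, 17]. The cubic normal form generator is that of Craig–Sulem [9]. Section 6 uses ideas from the paradifferential normal form of [2], the momentum multiplier of [4], and Alinhac's ghost weight [5].

## 2. Preliminaries

### 2.1. Standard facts

**Local theory** [2, §1.2]. For large integers $s$, data with sufficiently small $\|\cdot\|_s$ have a unique solution on a time interval of fixed length. The solution is continuous in the corresponding topology.

**Paralinearization** [2, Introduction §§2–3 and Chapter 2]. Let $\mathfrak a=1+B_t+VB_x$ be the Taylor coefficient. With the convention $T_1=\mathrm{Id}$,
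$$
\eta_t+\partial_x(T_V\eta)-|D|\varphi=f_1,\qquad \varphi_t+T_V\varphi_x+T_{\mathfrak a}\eta=f_2. \tag{2.1}
$$
If $s-\frac12>\gamma>3$, $\gamma\notin\frac12\mathbb N$, and the solution is small, then $\|f_1\|_{H^{s+\gamma-4}}\lesssim\|(\eta,\psi)\|_s^2$. With $\mathcal R$ denoting Bony's remainder,
$$
\begin{aligned}
f_2={}&(T_VT_{\eta_x}-T_{V\eta_x})B+(T_{VB_x}-T_VT_{B_x})\eta\\
&+\tfrac12\mathcal R(B,B)-\tfrac12\mathcal R(V,V)+T_V\mathcal R(B,\eta_x)-\mathcal R(B,V\eta_x).
\end{aligned}
$$
For $b,b'\in C^\gamma$, the operators $T_bT_{b'}-T_{bb'}$ and $\mathcal R(b,\cdot)$ gain $\gamma$ derivatives. We take $\gamma=s/2+1/4$. For large $s$, both $f_1$ and $f_2$ are then $O(\|(\eta,\psi)\|_s^2)$ in $H^{4s/3+1}$.

**Analyticity.** For $m\ge2$, the map $(\eta,\Lambda\psi)\mapsto G(\eta)\psi$ is analytic near zero from $H^{m+1}\times H^m$ to $H^{m-1}$. To see this, flatten the domain by $y\mapsto y-\eta(x)$, solve for the gradient of the potential by a Neumann series in $L^2_yH^m_x$, and take the conormal trace. The Taylor terms satisfy the Craig–Sulem recursion [8]:
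$$
G_0=|D|,\qquad G_m=\frac1{m!}|D|^{m-1}D\eta^mD-\sum_{j=1}^m\frac1{j!}|D|^j\eta^jG_{m-j}. \tag{2.2}
$$
The system is Hamiltonian, with conserved energy $H=\frac12\int(\eta^2+\psi G(\eta)\psi)\sim\|u\|_2^2$.

### 2.2. The bootstrap

Put
$$
\lambda=\varepsilon^{-400/s}.
$$

**Proposition 2.** There is an absolute constant $L$ such that the following holds for large $s$ and small $\varepsilon$. If
$$
T\le\varepsilon^{-10}\lambda^{-L},\qquad \sup_{[0,T]}\|(\eta,\psi)\|_s\le\varepsilon, \tag{2.3}
$$
then (1.2) holds on $[0,T]$, and
$$
\sup_{[0,T]}\|(\eta,\psi)\|_s\le C_s\big(\|(\eta,\psi)(0)\|_s+\lambda^{-1/4}\varepsilon\big).
$$

Theorem 1 follows by applying this with $\varepsilon$ replaced by $4C_s\varepsilon$, using continuity, the local theory and time reversal. From now on we assume (2.3).

Constants in $\lesssim$ may depend on $s$, on fixed cutoffs, and on a parameter $r$ introduced below. We write $X\lessapprox Y$ for $X\lesssim\lambda^CY$, where **$C$ is absolute**; in particular, it is independent of $s$, $r$ and $L$. Every fixed power of $|\log\varepsilon|$ is $\lesssim\lambda$.

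We choose $L$ larger than a suitable multiple of these exponents $C$. We then choose $s_0$ so large that $\lambda^L$ and all the factors $\lambda^C$ are at most $\varepsilon^{-1/2}$. Finally we take $\varepsilon$ small.

Space-time norms are over $[0,T]\times\mathbb R$. We write $f^y(x)=f(x+y)$, $f^+=f$, $f^-=\bar f$ and $\omega(\xi)=|\xi|^{1/2}$. We measure the separation of nonzero frequencies with the metric
$$
\delta(\xi,\xi')=\begin{cases}\min(1,|\log(\xi/\xi')|),&\xi\xi'>0,\\ 1,&\xi\xi'<0.\end{cases}
$$

### 2.3. Multilinear operators

Normalize $f(x)=\int e^{ix\xi}\hat f(\xi)\,d\xi$. A symbol $m$ on $\mathbb R^k$ and signs $\sigma\in\{\pm\}^k$ define
$$
M(f_1,\dots,f_k)(x)=\int e^{ix\,\sigma\cdot\xi}\,m(\xi)\prod_i\hat f_i(\xi_i)^{\sigma_i}\,d\xi .
$$
If $m$ is the Fourier transform of a finite measure, let $\|m\|_W$ be the total variation of that measure. In this case
$$
M(f_1,\dots,f_k)(x)=\int\prod_i f_i^{\sigma_i}(x+y_i)\,d\nu(y),\qquad |\nu|(\mathbb R^k)=\|m\|_W. \tag{2.4}
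$$
The norm $W$ is submultiplicative and does not increase under composition with linear maps.

Call $m$ *admissible with norm at most $A$* if it is a sum of terms $w\prod_j\operatorname{sgn}\ell_j$ with $\sum\|w\|_W\le A$. Here the $\ell_j$ are nonconstant affine functions, and their number in each term is bounded.

**Lemma 3.** Let $m$ be admissible with norm $A$. Let the $f_i$ have spectrum in $|\xi|\lesssim\lambda$ and satisfy $\|f_i\|_2\lesssim1$. For any fixed $N$, one can replace $m$ by a symbol of $W$ norm $\lesssim\lambda A$, independent of the $f_i$. The resulting error in $M$ is $O(A\varepsilon^N)$ in $L^\infty$, and also in $L^2$ if $k\ge2$.

*Proof.* Normalize $|\nabla\ell_j|=1$. On $|\xi|\lesssim\lambda$, either $\ell_j$ has constant sign or $|\ell_j|\lesssim\lambda$. In the second case, $\operatorname{sgn}\ell_j$ agrees outside the slab $|\ell_j|\le\varrho$ with a sum of $O(\log(\lambda/\varrho))$ smooth dyadic functions of $\ell_j$. Each has bounded $W$ norm.

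The error symbol is $O(A)$ and is supported in a set of measure $O(\varrho\lambda^k)$. By Cauchy–Schwarz, the Fourier transform of the error in $M$ is $O(A\varrho^{1/2}\lambda^k)$ in $L^1$. If $k\ge2$, it is $O(A\lambda^k)$ in $L^\infty$ by Young's inequality. Interpolate, and take $\varrho$ to be a high power of $\varepsilon$. ∎

We fix $N=10^4$ and call such errors *negligible*. They remain harmless after integration in time and division by any normalizing factor used below.

Call a symbol *piecewise smooth* if it is a finite sum of smooth functions multiplied by products of absolute values of linear forms.

**Lemma 4.** Let $g$ be compactly supported and piecewise smooth. Then $\|g\|_W\lesssim1$. If $g$ vanishes on the linear subspace $\{\ell_1=\dots=\ell_n=0\}$, then
$$
g=\sum_{j=1}^n\ell_jg_j+g_0,\qquad \|g_j\|_W\lesssim|\log\varepsilon|\quad(j\ge1),\qquad \|g_0\|_W\lesssim\varepsilon^N.
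$$

*Proof.* For $\chi\in C_c^\infty$, the Fourier transform of $|t|\chi(t)$ is $O(\langle y\rangle^{-2})$. Taking convolutions, we see that $g$ is the Fourier transform of a finite measure with mass $O(1/R)$ outside $|y|\le R$. Truncation at $R=\varepsilon^{-N}$ gives $g=g'+g''$, with $\|\nabla g'\|_W\lesssim|\log\varepsilon|$ and $\|g''\|_W\lesssim\varepsilon^N$.

Let $\pi$ be a linear projection onto the subspace. Since $g\circ\pi=0$,
$$
g(\xi)=(\xi-\pi\xi)\cdot\int_0^1\nabla g'\big(\pi\xi+\tau(\xi-\pi\xi)\big)\,d\tau+g''(\xi)-g''(\pi\xi).
$$
The components of $\xi-\pi\xi$ are combinations of the $\ell_j$. ∎

## 3. A partial normal form

A real homogeneous Hamiltonian $F(u)=\sum_\sigma\int M_\sigma(u,\dots,u)\,dx$ is determined by its symbols on the hyperplanes $\Gamma_\sigma=\{\sigma\cdot\xi=0\}$. We take them symmetric under simultaneous permutations of $\xi$ and $\sigma$. Signs are *balanced* if $\sum\sigma_i=0$. The *diagonal* is the line on which all the $\xi_i$ are equal.

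The Hamiltonian vector field and Poisson bracket are
$$
X_F=-2i\Lambda\frac{\delta F}{\delta\bar u},\qquad \{F,F'\}=dF\cdot X_{F'}.
$$
Thus $X_F$ is $\Lambda$ applied to operators whose symbols are those of $F$, up to constants, with one variable serving as the output frequency. For $H_2=\frac12\int|u|^2$, the bracket $\{F,H_2\}$ multiplies the symbols of $F$ by $-i\Omega$, where
$$
\Omega=\sum_i\sigma_i\omega(\xi_i).
$$

Let $v=1_{|D|\le\lambda}u$.

**Proposition 5.** There are real Hamiltonians $K_k$ of degree $k$ and a function $z$, with spectrum in $|\xi|\lesssim\lambda$, such that
$$
z_t+i\Lambda z=\sum_{k=4}^{401}X_{K_k}(z)+e,\qquad \|e\|_2\lessapprox\varepsilon^{400},\qquad \|z-v\|_{H^s}\lessapprox\varepsilon^2. \tag{3.1}
$$
Up to an error $\lessapprox\varepsilon^{400}$ in $H^{20}$, $u$ equals $z$ plus a polynomial in $z,\bar z$ of order at least two. The symbols of this polynomial and of the $K_k$ have admissible norm $\lessapprox1$ on $|\xi|\lesssim\lambda$.

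Moreover, $K_k=K_k^{\rm d}+K_k^{\rm s}$ for $k=4,6$. For an absolute constant $0<\vartheta<1/100$, the following hold.

1. $K_k^{\rm d}$ is real and has only balanced signs. Its symbols are piecewise smooth away from zero, homogeneous of degree $k-2$, and supported in a narrow cone around the diagonal.
2. On the support of $K_4^{\rm s}$, the frequencies split into two pairs, each with $\delta\ge10\vartheta$.
3. On the supports of $K_5$ and $K_6^{\rm s}$, some pair has $\delta\ge10\vartheta$.

*Proof.* **The cubic terms.** Let $\mathcal H$ be the Hilbert transform, so that $|D|=\mathcal H\partial_x$. The cubic part of $H$ is $H_3=\frac12\int\eta(\psi_x^2-(|D|\psi)^2)$. Set
$$
F_3=-\tfrac12\int(\mathcal H\eta)^2|D|\psi .
$$
Differentiate along $\eta_t=|D|\psi$, $\psi_t=-\eta$, and use $2\mathcal H(f\mathcal Hf)=(\mathcal Hf)^2-f^2$. This gives
$$
\{F_3,H_2\}=\int\mathcal H\eta\;\psi_x\,\mathcal H\psi_x=H_3 .
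$$

Let $\mathcal T$ be the span of the functionals of $(\eta,\psi)$, of degree at least three, whose symbols are products of:

- a polynomial in the partial sums of the frequencies and their absolute values;
- a factor $1$ or $\operatorname{sgn}\xi_i$ for each $\eta$;
- a factor $\xi_i$ or $|\xi_i|$ for each $\psi$.

This class contains $F_3$ and, by (2.2), all Taylor terms $H_k$ with $k\ge3$. A Poisson bracket contracts one $\eta$ with one $\psi$. Their two factors multiply to $\pm\ell$ or $\pm|\ell|$, where $\ell$ is a partial sum. Hence $\mathcal T$ is closed under brackets.

Composing $H$ with the formal time-one flow of $F_3$ therefore gives $H_2+\sum_{k\ge4}H_k'$ with $H_k'\in\mathcal T$. In the variable $u$, the symbols of $H_k'$ are homogeneous of degree $k-2$ and admissible on bounded sets. They are piecewise smooth wherever no individual frequency vanishes.

**The quartic terms.** Suppose three frequencies on $\Gamma_\sigma$ equal $\xi\ne0$. Let $q\in\{\pm1,\pm3\}$ be the sum of their signs, and $\sigma_4$ the remaining sign. Then
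$$
\xi_4=-\sigma_4q\xi,\qquad \Omega=(q+\sigma_4|q|^{1/2})\,\omega(\xi).
$$
These configurations form finitely many rays. Among them, $\Omega$ vanishes only on the balanced diagonal.

Choose smooth homogeneous cutoffs, equal to one near these rays and with small disjoint conical supports. Choose them invariant under permutations and under $\sigma\mapsto-\sigma$. They give
$$
H_4'=K_4^{\rm d}+H_4^{\rm n}+K_4^{\rm s}.
$$
Here $K_4^{\rm d}$ is the part near the balanced diagonal. The term $H_4^{\rm n}$ is the part near the other rays, where $\Omega$ is smooth and nonzero. Define $F_4$ by multiplying the symbols of $H_4^{\rm n}$ by $i/\Omega$. Composition with its formal flow gives $H_2+\sum_{k\ge4}K_k$, with
$$
K_4=K_4^{\rm d}+K_4^{\rm s},\qquad K_5=H_5',\qquad K_6=H_6'+\{H_4'-\tfrac12H_4^{\rm n},F_4\}.
$$

Near the sextic diagonal, the contracted frequency in this bracket is a signed sum of three nearly equal numbers, so it is nonzero. Thus $K_6$ is piecewise smooth there. A conical cutoff around the balanced diagonal defines $K_6^{\rm d}$, and assertion 1 follows.

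Suppose each of the three pairings of four frequencies contains a pair with $\delta<10\vartheta$. Pairs from different pairings share an index, so three frequencies lie within $20\vartheta$ of one another. For small $\vartheta$, such a point is outside the support of $K_4^{\rm s}$. This proves assertion 2. Nearly equal frequencies can satisfy $\sigma\cdot\xi=0$ only if $\sigma$ is balanced, which proves assertion 3.

A symbol that is homogeneous of positive degree and admissible on an annulus is admissible on a ball, by dyadic summation. Brackets also preserve admissibility. Scaling gives the asserted admissible norms.

**The change of unknown.** Let $\Phi$ be the inverse of the composed formal transformation, truncated at degree $400$, and set $z=\Phi(v)$. All symbols have polynomial growth. Hence all these polynomial maps are bounded between Sobolev spaces with an absolute loss of derivatives. Since $\|\Lambda(\psi-\varphi)\|_{H^{s-1/2}}\lesssim\varepsilon^2$, we have $\|v\|_{H^s}\lesssim\varepsilon$. This gives the last bound in (3.1).

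For any absolute $m$, the quantities $u-v$ and $v_t-X_H(v)$ are $\lessapprox\varepsilon\lambda^{-s}=\varepsilon^{401}$ in $H^m$. The map
$$
v\longmapsto d\Phi(v)X_H(v)+i\Lambda\Phi(v)-\sum_{k=4}^{401}X_{K_k}(\Phi(v))
$$
is analytic from a ball in some such $H^m$ to $L^2$. By construction, its Taylor terms of degree at most $400$ vanish. This bounds $e$. The same argument for the truncated inverse of $\Phi$ gives the formula for $u$. ∎

## 4. Local conservation laws

### 4.1. Space-time norms

A *band* is an interval $I\subset\mathbb R\setminus\{0\}$ of $\delta$-diameter at most $\vartheta$. Put
$$
\mu_I=\sup_I|\xi|,\qquad z_I=1_I(D)z,\qquad c(\mu)=\varepsilon\min(\langle\mu\rangle,\lambda^{1/2})^{-s},\qquad c_I=c(\mu_I).
$$
Then $\|z_I\|_2\lesssim c_I$ and $c_I\ge\varepsilon^{201}$. For $0<r\le\vartheta$, define
$$
\mathbf B(r)=\sup_{\delta(I,I')\ge r}\ \sup_y\frac{\|z_Iz_{I'}^y\|_{L^2_{t,x}}^2}{c_I^2c_{I'}^2},\qquad
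\mathbf Q=\sup_{I,I'\text{ of the same sign}}\ \sup_y\frac{\|\partial_x(z_I\overline{z_{I'}^y})\|_{L^2_{t,x}}^2}{\max(\mu_I,\mu_{I'})^2c_I^2c_{I'}^2}.
$$
Write $\mathbf B=\mathbf B(\vartheta)$ and $\mathbf S=T^{1/3}\mathbf Q^{2/3}$. By Bernstein's inequality, each quotient above is
$$
\lesssim T\min(\mu_I,\mu_{I'},\lambda). \tag{4.1}
$$
The same bound on subintervals shows that $\mathbf B(r)$ and $\mathbf Q$ are continuous in $T$ and vanish at $T=0$.

For $\rho\ge0$, one has $\|\rho\|_\infty^3\lesssim\|\rho\|_1\|\rho_x\|_2^2$. Apply this to $\rho=|z_I|^2$ and use Hölder's inequality in time. We obtain
$$
\|z_I\|_{L^6_{t,x}}^6\lessapprox c_I^6\,\mathbf S,\qquad \|z_I\|_{L^8_{t,x}}^8\lessapprox c_I^8\,\mathbf Q. \tag{4.2}
$$
The errors in the conservation laws will be measured by
$$
\mathbf E=\varepsilon+\varepsilon^2\mathbf B+\varepsilon^3(\mathbf{BS})^{1/2}+\varepsilon^4(\mathbf{BQ})^{1/2}+\varepsilon^4\mathbf Q+\varepsilon^5(\mathbf{SQ})^{1/2}. \tag{4.3}
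$$
The essential point is that the term $\varepsilon^4\mathbf S$, which a general sextic error would produce, does not occur.

### 4.2. The corrected laws

A *bump of size $\mu$* is a real smooth function $a$, supported in an interval of $\delta$-diameter at most $2\vartheta$ on which $|\xi|\sim\mu$, and satisfying $|a^{(j)}|\lesssim_j\mu^{-j}$. We use only sizes $\varepsilon^{101}\le\mu\lesssim\lambda$. Let $\iota=\pm1$ be the sign of its support.

For $f=a(D)z$, define
$$
m_0(f)=|f|^2,\qquad m_1(f)=2\operatorname{Re}(\bar f\Lambda f),\qquad m_2(f)=2\operatorname{Re}(\bar f\Lambda^2f)+2|\Lambda f|^2 .
$$
The symbol of $m_p$ is $(\omega(\xi)+\omega(\xi'))^p$. Since $\xi-\xi'=\iota(\omega(\xi)^2-\omega(\xi')^2)$, the linear flow satisfies
$$
\partial_tm_p+\iota\,\partial_xm_{p-1}=0,\qquad p=1,2.
$$

**Proposition 6.** Let $a$ be a bump of size $\mu$, let $p\in\{1,2\}$, and let $0<r\le\vartheta$. There are real quartic expressions $\rho_p,J_p$ in $z$ such that
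$$
\partial_t\big(m_p(f)+\rho_p\big)+\partial_x\big(\iota m_{p-1}(f)+J_p\big)=R_p,\qquad \|R_p\|_{L^1_{t,x}}\lessapprox\mu^{p/2}c(\mu)^2\,\mathbf E. \tag{4.4}
$$
Their symbols have $W$ norm $\lessapprox\mu^{(p+3)/2}$ and are supported where all $\iota\xi_i\sim\mu$. They also have the following property.

**(P)** The symbols vanish if all four frequencies lie within distance $r/20$ of a point $\xi_*$ with $\delta(\xi_*,\operatorname{supp}a)\ge r/2$.

*Proof.* Write $X_k^{\rm d},X_k^{\rm s}$ for the vector fields of $K_k^{\rm d},K_k^{\rm s}$, and put $c=c(\mu)$. Whenever we use Lemma 4, we first rescale to $\mu=1$.

**Step 1: the quartic self-interaction.** The expression $dm_p(f)\cdot a(D)X_4^{\rm d}(z)$ has a compactly supported, piecewise smooth symbol $q$ on $\mathbb R^4$, with signs $\sigma=(+,-,+,-)$. Symmetrize it in $\xi_1,\xi_3$ and in $\xi_2,\xi_4$.

The integral of this expression is $\{\int m_p(a(D)z),K_4^{\rm d}\}$. On $\Gamma_\sigma$, therefore, $q$ is a constant times the symbol of $K_4^{\rm d}$ multiplied by
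$$
\sum_i\sigma_iA(\xi_i),\qquad A=\omega^{p+1}a^2 .
$$
At the point $(\xi,\xi+h,\xi+h+k,\xi+k)\in\Gamma_\sigma$,
$$
\sum_i\sigma_iA(\xi_i)=hk\int_0^1\!\!\int_0^1A''(\xi+\tau h+\tau'k)\,d\tau\,d\tau' .
$$
The same formula holds for $\Omega$, with $\omega''<0$ in place of $A''$. Hence $q/(i\Omega)$ is piecewise smooth on $\Gamma_\sigma$. It vanishes unless the convex hull of the four frequencies meets $\operatorname{supp}a$.

Extend this quotient to $\mathbb R^4$ through the projection
$$
\pi\xi=(\xi_1,\xi_2,\xi_3,\xi_1-\xi_2+\xi_3),
$$
and multiply by a smooth cutoff to $|\sigma\cdot\xi|\ll\mu$. Call the result $n$, and let $\rho_p$ have symbol $n$.

The symbol $q-i\Omega n$ vanishes on $\Gamma_\sigma$. By Lemma 4 it equals $(\sigma\cdot\xi)g_1+g_0$, with $g_0$ negligible in $W$. Multiply this identity by a cutoff that equals one on the support of $q-i\Omega n$ and is supported in a small neighborhood of it. Let $J_p$ have symbol $ig_1$ times this cutoff. Then
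$$
dm_p(f)\cdot a(D)X_4^{\rm d}+d\rho_p\cdot(-i\Lambda z)+\partial_xJ_p
$$
is negligible in $L^1_x$. We may replace $\rho_p$ and $J_p$ by their real parts. Their symbol bounds follow by scaling.

Both $q$ and $n$ vanish when all frequencies lie within $r/10$ of a point $\xi_*$ as in (P). Thus (P) holds if the last neighborhood is small enough.

Up to a negligible term, we are left with
$$
R_p=dm_p(f)\cdot a(D)\Big(X_4^{\rm s}+\sum_{k\ge5}X_{K_k}+e\Big)+d\rho_p\cdot\Big(\sum_{k\ge4}X_{K_k}+e\Big). \tag{4.5}
$$
The terms containing $e$ are $\lessapprox T\mu^{p/2}c\,\varepsilon^{400}\le\varepsilon\mu^{p/2}c^2$ in $L^1_{t,x}$.

**Step 2: the sextic self-interaction.** Consider
$$
\mathcal N(z)=dm_p(f)\cdot a(D)X_6^{\rm d}(z)+d\rho_p(z)\cdot X_4^{\rm d}(z).
$$
This has three factors $z$ and three factors $\bar z$. Its symbol $g$ is piecewise smooth and supported where all $\iota\xi_i\sim\mu$.

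We claim that $g$ vanishes on the diagonal. The value $g(\xi,\dots,\xi)$ is obtained by evaluating $\mathcal N$ on $z=e^{i\xi x}$. Since $K_k^{\rm d}$ is real and has balanced signs, its symmetric symbol is real on the diagonal. Therefore
$$
X_k^{\rm d}(e^{i\xi x})=i\gamma_k(\xi)e^{i\xi x},\qquad \gamma_k(\xi)\in\mathbb R .
$$
Both $m_p$ and $\rho_p$ are invariant under $z\mapsto e^{i\theta}z$. Their derivatives in the direction $iz$ vanish, which proves the claim.

The diagonal is the common zero set of the forms $\xi_i-\xi_j$ with $\sigma_i=+$ and $\sigma_j=-$. Lemma 4 gives, up to a symbol negligible in $W$,
$$
g=\sum_{\sigma_i=+,\ \sigma_j=-}\frac{\xi_i-\xi_j}{\mu}\,g_{ij},\qquad \|g_{ij}\|_W\lessapprox\mu^{p/2}.
$$
By (2.4), $\mathcal N$ is thus a superposition of products of $\mu^{-1}\partial_x(z_I^y\overline{z_{I'}^{y'}})$ and four further translated factors. All the bands involved have size comparable to $\mu$. Put the first expression in $L^2$ and the other four in $L^8$. By (4.2),
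$$
\|\mathcal N\|_{L^1_{t,x}}\lessapprox\mu^{p/2}c^6\mathbf Q\le\mu^{p/2}c^2\varepsilon^4\mathbf Q,
$$
up to a negligible error.

**Step 3: the other terms of (4.5).** Split each input into $O(|\log\varepsilon|)$ bands and a part with $|\xi|\le\varepsilon^{2N}$. That last part is negligible by Bernstein's inequality. Discard the tuples of bands on which the symbol vanishes.

Apply Lemma 3 to the vector field. Its $L^2$ error multiplies an $L^2$ function, so it is negligible in $L^1$. A term of total degree $k$ is now a superposition, of mass $\lessapprox\mu^{p/2}$, of products of $k$ translated band functions. At least two of the bands have size $\gtrsim\mu$. Hence the product of the $c_I$ is $\lesssim c^2\varepsilon^{k-2}$.

In the first part of (4.5), the frequency of the factor $f$ is within $2\vartheta$ of the output frequency of the vector field. The separated pairs in Proposition 5 therefore give pairs of bands at distance at least $\vartheta$. In $d\rho_p\cdot X_4^{\rm s}$, one separated pair consists of two inputs of $X_4^{\rm s}$. Hölder's inequality gives the following bounds.

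| Degree | Factors | Bound divided by $\mu^{p/2}c^2$ |
|---|---|---|
| $4$ | two separated pairs in $L^2$ | $\varepsilon^2\mathbf B$ |
| $5$ | one separated pair in $L^2$, three factors in $L^6$ | $\varepsilon^3(\mathbf{BS})^{1/2}$ |
| $6$ | one separated pair in $L^2$, four factors in $L^8$ | $\varepsilon^4(\mathbf{BQ})^{1/2}$ |
| $\ge7$ | three in $L^6$, four in $L^8$, the rest in $L^\infty$ | $\varepsilon^5(\mathbf{SQ})^{1/2}$ |

This proves (4.4). ∎

## 5. Bilinear estimates and the low frequencies

**Proposition 7.** For $0<r\le\vartheta$,
$$
\mathbf Q\lessapprox(1+\mathbf E)^2+\varepsilon^2\mathbf S,\qquad
\mathbf B(r)\lessapprox(1+\mathbf E)^2+\varepsilon^2\big(\mathbf B(r/100)\,\mathbf Q\big)^{1/2}. \tag{5.1}
$$

*Proof.* Fix bands $I,I'$ from the relevant supremum. For $\mathbf Q$, take $r=\vartheta$. By (4.1), we may assume that both sizes are at least $\varepsilon^{10}$.

Choose bumps $a,a'$ equal to one on $I,I'$ and supported within distance $r/4$ of them. Let $\iota,\iota'$ be their signs, and set
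$$
f=a(D)z,\qquad g=(a'(D)z)^y,\qquad \mu=\max(\mu_I,\mu_{I'}),\qquad P=\mu\,c_I^2c_{I'}^2 .
$$

**The positive term.** Suppose that $\rho_t+J_x=R$ and $\rho'_t+J'_x=R'$. Differentiating $\iint_{x<x'}\rho(x)\rho'(x')$ in time gives
$$
\Big|\iint(\rho J'-J\rho')\,dx\,dt\Big|\lesssim\big(\|\rho\|_{L^\infty_tL^1_x}+\|R\|_{L^1_{t,x}}\big)\big(\|\rho'\|_{L^\infty_tL^1_x}+\|R'\|_{L^1_{t,x}}\big).
$$
Apply this to the laws (4.4) for $f$ and $g$, first with indices $(2,1)$ and then with indices $(1,2)$. Take $\iota'$ times the first integral minus $\iota$ times the second. This yields
$$
\Big|\iint m_2(f)m_0(g)-2\iota\iota'm_1(f)m_1(g)+m_0(f)m_2(g)\Big|\lessapprox P(1+\mathbf E)^2+\mathrm{Err}_1. \tag{5.2}
$$
Here $\mathrm{Err}_1$ collects the absolute integrals of the products containing a correction $\rho_p$ or $J_p$.

Let $\omega_1,\dots,\omega_4$ be the values of $\omega$ for the factors $f,\bar f,g,\bar g$, and put $\Omega=\omega_1-\omega_2+\omega_3-\omega_4$. The integrand in (5.2) has symbol
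$$
\big(\omega_1+\omega_2-\iota\iota'(\omega_3+\omega_4)\big)^2=\Omega^2+
\begin{cases}4(\omega_1-\omega_4)(\omega_2-\omega_3),&\iota=\iota',\\ 4(\omega_1+\omega_3)(\omega_2+\omega_4),&\iota=-\iota'.\end{cases}
$$
The last term is the symbol of $4|\mathcal A(f,g)|^2$, where
$$
\mathcal A(f,g)=\begin{cases}\Lambda f\,\bar g-f\,\Lambda\bar g,&\iota=\iota',\\ \Lambda f\,g+f\,\Lambda g,&\iota=-\iota'.\end{cases}
$$

Let $\Theta(t)$ be the spatial integral of the quartic expression with symbol $i\Omega$. Bernstein's inequality gives $|\Theta|\lessapprox P$. Along the linear flow, $\Theta'$ has symbol $\Omega^2$. The contribution of $e$ to $\int\Theta'\,dt$ is $\lessapprox P$, by (3.1) and Bernstein's inequality. Let $\mathrm{Err}_2$ collect the absolute contributions of the $X_{K_k}$. Then
$$
\|\mathcal A(f,g)\|_{L^2_{t,x}}^2\lessapprox P(1+\mathbf E)^2+\mathrm{Err}_1+\mathrm{Err}_2. \tag{5.3}
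$$

**The errors.** Expand them as in Step 3 of Proposition 6, using bands of diameter at most $r/100$. Every term has degree $k\ge6$ and kernel mass $\lessapprox\mu$. For $\mathrm{Err}_2$, one factor $\mu^{1/2}$ comes from $\Omega$ and another from the $\Lambda$ in $X_{K_k}$.

At least two bands have size $\gtrsim\mu_I$, and two others have size $\gtrsim\mu_{I'}$. So the product of the envelopes is $\lesssim c_I^2c_{I'}^2\varepsilon^{k-4}$. Putting six factors in $L^6$ and the rest in $L^\infty$ gives, up to negligible errors,
$$
\mathrm{Err}_1+\mathrm{Err}_2\lessapprox P\varepsilon^2\mathbf S .
$$

Now suppose that $\delta(I,I')\ge r$. There are three kinds of terms.

- Products of two corrections have degree eight. They are $\lessapprox P\varepsilon^4\mathbf Q\le P\mathbf E$.
- Each term of $\mathrm{Err}_2$ retains a factor from $f$ and a factor from $g$. Their bands are at distance at least $r/2$.
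- A product of one correction and one $m_j$ contains two bands at distance at least $r/20-2r/100$, by (P).

In the last two cases, put the separated pair in $L^2$, four factors in $L^8$, and the rest in $L^\infty$. The result is $\lessapprox P\varepsilon^2(\mathbf B(r/100)\mathbf Q)^{1/2}$.

**Recovering the norms.** Let $A(\xi,\xi')=\omega(\xi)-\iota\iota'\omega(\xi')$ be the symbol of $\mathcal A$. If $\delta(I,I')\ge r$, then $1/A$, smoothly localized near $I\times I'$, has $W$ norm $\lesssim\mu^{-1/2}$. This follows by rescaling the two variables separately. If $\iota=\iota'$, then $(\xi-\xi')/A=\iota(\omega(\xi)+\omega(\xi'))$, similarly localized, has $W$ norm $\lesssim\mu^{1/2}$.

The symbol $1_I(\xi)1_{I'}(\xi')$ is admissible. Lemma 3 and (2.4) therefore give, in the respective cases and up to negligible errors,
$$
\|z_Iz_{I'}^y\|_{L^2_{t,x}}\lessapprox\mu^{-1/2}\sup_{y'}\|\mathcal A(f,g^{y'})\|_{L^2_{t,x}},
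$$
$$
\|\partial_x(z_I\overline{z_{I'}^y})\|_{L^2_{t,x}}\lessapprox\mu^{1/2}\sup_{y'}\|\mathcal A(f,g^{y'})\|_{L^2_{t,x}}.
$$
Since (5.3) is uniform in the translation, (5.1) follows. ∎

### Closing the estimates

Put $\tau=\lambda^{-L}$, so that $T\le\varepsilon^{-10}\tau$ and $\tau\ge\varepsilon^{1/2}$. Suppose that $\mathbf E\le1$. Then (5.1) gives $\mathbf Q\lessapprox1+\varepsilon^2T^{1/3}\mathbf Q^{2/3}$. Consequently
$$
\mathbf Q\lessapprox1+\varepsilon^6T\lesssim\varepsilon^{-4}\tau,\qquad \mathbf S\lessapprox\varepsilon^{-6}\tau .
$$
The second inequality in (5.1) becomes
$$
\mathbf B(r)\le C_{s,r}\,\lambda^C\big(1+\mathbf B(r/100)^{1/2}\big).
$$
Iterate this $j$ times, starting at $r=\vartheta$ and ending with (4.1). We get $\mathbf B\lesssim_j\lambda^{2C}\varepsilon^{-11\cdot2^{-j}}$. Choose $j$, depending only on $s$, so that the last factor is at most $\lambda$. Thus $\mathbf B\lessapprox1$.

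Substitution in (4.3) gives $\mathbf E\lessapprox\tau^{1/2}$. For a sufficiently large absolute $L$, this implies $\mathbf E\le1/2$. By continuity in $T$, the assumption $\mathbf E\le1$ holds throughout. Increasing $L$ if necessary, we conclude that
$$
\|R_p\|_{L^1_{t,x}}\lesssim\lambda^{-1}\mu^{p/2}c(\mu)^2. \tag{5.4}
$$

Now integrate (4.4) with $p=1$. Since $\|\rho_1\|_{L^1_x}\lessapprox\varepsilon^2\mu^{1/2}c(\mu)^2$, we obtain
$$
\Big|\int\omega\,a^2\big(|\hat z(t)|^2-|\hat z(0)|^2\big)\,d\xi\Big|\lesssim\lambda^{-1}\mu^{1/2}c(\mu)^2. \tag{5.5}
$$
A real $\phi$ supported in a band can be written as $\omega(a_+^2-a_-^2)$. Here $a_\pm=(\chi\pm\phi/\omega)/2$, and $\chi$ is a bump equal to one on that band. Since $\|u-z\|_2\lessapprox\varepsilon^2$, a partition of unity proves (1.2).

Next multiply (5.5) by $\mu^{2s-1/2}$, and sum over $O(|\log\varepsilon|)$ bumps covering $1\le|\xi|\le\lambda^{1/2}$. Frequencies below one are controlled by the conserved energy. We obtain
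$$
\|1_{|D|\le\lambda^{1/2}}z(t)\|_{H^s}\lesssim\|(\eta,\psi)(0)\|_s+\lambda^{-1/4}\varepsilon. \tag{5.6}
$$

## 6. The high frequencies

### 6.1. A momentum law

Choose $O(|\log\varepsilon|)$ bumps $a$, with boundedly many in each dyadic range, whose sum is one on the part of the spectrum of $z$ where $|\xi|\ge\varepsilon^{100}$. Put
$$
Z_0=\sum_a|a(D)z|^2,\qquad Z=Z_0+\varepsilon^{40}.
$$
Then $Z\lesssim\varepsilon^2$ and $|z|\lessapprox Z^{1/2}$.

We write $\operatorname{Av}F$ for an average of spatial translates of $F$ against a probability measure independent of $t$. In the average of a product, the factors may be translated separately. The measure may change from line to line. Write
$$
g=O_1\ \text{ if }\ |g|\lessapprox\operatorname{Av}Z^{1/2},\qquad g=O_2\ \text{ if }\ |g|\lessapprox\operatorname{Av}Z .
$$
A product of two $O_1$ quantities is $O_2$.

Consider an analytic map from a ball in $H^{20}$ to $L^\infty$ that vanishes at zero and has Taylor symbols of admissible norm $\lessapprox1$. By Proposition 5 and Lemma 3, its value at $u$ is $O_1$, and its nonlinear part is $O_2$. This applies to all coefficients below and to the derivatives of them that we use. Indeed, by (2.2), their Taylor terms are built from products and the multipliers $\partial_x$, $\Lambda$, $\partial_x\Lambda^{-1}$ and $\operatorname{sgn}D$.

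Multiply the laws (4.4) with $p=1$ by their signs $\iota$, and sum over $a$. Using (5.4), we get
$$
\rho_t+\partial_x(Z_0+J)=R,\qquad \|\rho\|_{L^\infty_tL^1_x}+\|R\|_{L^1_{t,x}}\lessapprox\varepsilon^2,\qquad |J|\lessapprox\varepsilon^2\operatorname{Av}Z. \tag{6.1}
$$
We also need the more precise bound
$$
|\rho|\lesssim\lambda^{1/16}\operatorname{Av}Z. \tag{6.2}
$$
To prove it, note that a bump of size $\mu\le\lambda^{1/8}$ contributes $|m_1(a(D)z)|\lesssim\mu^{1/2}\operatorname{Av}Z$. The larger bumps contribute $O(\varepsilon^{100})$ in total, since $\|z\|_{H^s}\lesssim\varepsilon$. The quartic corrections are $\lessapprox\varepsilon^2\operatorname{Av}Z$.

### 6.2. Removing the linear coefficients of order zero

Set
$$
\alpha=\sqrt{\mathfrak a},\qquad U=T_\alpha\eta+i\Lambda\varphi,\qquad \beta=\frac{\alpha_t+V\alpha_x}{\alpha}-V_x .
$$
Apply $T_\alpha$ and $i\Lambda$ to the two equations in (2.1), and add. Up to $O(\varepsilon)$ in $H^{4s/3}$,
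$$
U_t+T_VU_x+iT_\alpha\Lambda U=T_\beta\operatorname{Re}U-i[\Lambda,T_\alpha]\operatorname{Re}U-i[\Lambda,T_V]\partial_x\Lambda^{-1}\operatorname{Im}U. \tag{6.3}
$$

Let $U_\mu$ be the smooth dyadic pieces of $U$. Fix a dyadic $\mu\ge\lambda^{1/4}$, and put $\tilde U=\sum_{\mu/64\le\mu'\le64\mu}U_{\mu'}$. Call an error *small* if it is $O(\varepsilon^{30}\mu^{-s-1})$ in $L^\infty_tL^2_x$. The error in (6.3), localized to frequencies comparable to $\mu$, is small.

Truncate the coefficients smoothly to frequencies at most $c_0\mu$, where $c_0$ is a small absolute constant, and keep the same notation. They are bounded in $C^{s/2+1}$, so this produces only small errors. Paraproducts now become products at the frequencies under consideration. Define the skew-adjoint operator
$$
\mathcal L=\tfrac12(V\partial_x+\partial_xV)+\tfrac i2(\alpha\Lambda+\Lambda\alpha)=i\Lambda+\mathcal L_1 .
$$

Let $b(g,h)$ denote any bilinear operator with symbol $b_0(\kappa/\mu,\xi/\mu)$. Here $b_0$ is uniformly smooth and supported where $|\kappa|\ll|\xi|\sim1$. The symbols of these operators have bounded $W$ norm. Each commutator symbol contains a factor $\kappa$, so localizing (6.3) gives
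$$
(\partial_t+\mathcal L)U_\mu=\sum b(g,\tilde U^{\sigma'})+\text{small},\qquad g\in\{V_x,\alpha_x,\beta\},\quad\sigma'=\pm. \tag{6.4}
$$
The symbols here may be taken supported in $\mu/4\le|\xi|\le4\mu$. On the frequencies $\mu/8\le|\xi|\le8\mu$, the function $(\partial_t+\mathcal L)\tilde U$ is also a sum of this form, with somewhat wider supports.

**Lemma 8.** There is a function $W$, with spectrum in $|\xi|\sim\mu$, such that
$$
|W-U_\mu|\lessapprox\varepsilon\operatorname{Av}|\tilde U|,\qquad (\partial_t+\mathcal L)W=h+\text{small},\qquad |h|\lessapprox\operatorname{Av}(Z|\tilde U|).
$$

*Proof.* The linear parts of $V_x$, $\alpha_x$ and $\beta$ are $\psi_{xx}$, $-\frac12|D|\eta_x$ and $-\frac12\psi_{xx}$. Modulo $O_2$, each $g$ in (6.4) is therefore a combination of truncations of
$$
g=|D|^j1_{\pm D>0}\,u^\sigma,\qquad j\in\{3/2,2\}.
$$
These satisfy $(\partial_t+i\sigma\Lambda)g=O_2$.

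For each resulting term $b(g,\tilde U^{\sigma'})$, let $n(g,\tilde U^{\sigma'})$ have the symbol of $b$ multiplied by $i/\Psi$, where
$$
\Psi=\omega(\xi+\kappa)-\sigma'\omega(\xi)-\sigma\omega(\kappa).
$$
If $\sigma'=+$, put $d=(\omega(\xi+\kappa)-\omega(\xi))/\kappa$, a smooth symbol of size $\mu^{-1/2}$. If $\sigma'=-$, put $d'=\omega(\xi+\kappa)+\omega(\xi)\sim\mu^{1/2}$. In the two cases, respectively,
$$
\frac1\Psi=-\frac{d\operatorname{sgn}\kappa+\sigma|\kappa|^{-1/2}}{1-|\kappa|d^2},\qquad \frac1\Psi=\frac{d'+\sigma|\kappa|^{1/2}}{d'^2-|\kappa|}.
$$
The sign of $\kappa$ is fixed on the spectrum of $g$. So $n$ is a sum of terms $b(g',\tilde U)$ in the first case, and of terms $\mu^{-1/2}b(g',\tilde U^-)$ in the second. Each $g'$ has the same form as $g$, with $1\le j\le5/2$.

Set $W=U_\mu+\sum n$. The first bound follows. The corrections cancel the linear coefficients in (6.4). Apart from terms with $O_2$ coefficients and small errors, what remains is a sum of
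$$
n\big((\partial_t+i\sigma\Lambda)g,\tilde U^{\sigma'}\big),\qquad
n\big(g,((\partial_t+\mathcal L)\tilde U)^{\sigma'}\big),\qquad
\mathcal L_1n(g,\tilde U^{\sigma'})-n\big(g,(\mathcal L_1\tilde U)^{\sigma'}\big).
$$
The first has an $O_2$ coefficient. The second has two $O_1$ coefficients, up to a small error.

In the third, let $\kappa'$ be the frequency of $V$. The transport part acting on a term $b(g',\cdot)$ has symbol
$$
i(\xi+\kappa+\kappa'/2)\,b(\kappa,\xi)-i(\xi+\kappa'/2)\,b(\kappa,\xi+\kappa').
$$
This equals $\kappa b_1+\kappa'b_2$ with $\|b_1\|_W+\|b_2\|_W\lesssim1$. The derivative therefore falls on $g'$ or $V$, and again there are two $O_1$ coefficients.

For $\sigma'=+$, the same cancellation applies to the part containing $\alpha-1$. For $\sigma'=-$, that part costs $\mu^{1/2}$, which is compensated by the factor $\mu^{-1/2}$ in $n$. ∎

### 6.3. The weighted energy estimate

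Define
$$
N_\mu^2=\sup_t\|U_\mu\|_2^2+\varepsilon^{-1}\sup_y\iint Z^y|U_\mu|^2,\qquad
\tilde N_\mu^2=\sum_{\mu/64\le\mu'\le64\mu}N_{\mu'}^2 .
$$
By Lemma 8 and Cauchy–Schwarz,
$$
\iint|(\partial_t+\mathcal L)W|\,|W|\lesssim\lambda^C\varepsilon\tilde N_\mu^2+\varepsilon^{20}\mu^{-s-1}\tilde N_\mu\lesssim\mathcal D,
$$
where
$$
\mathcal D=\varepsilon^{1/2}\tilde N_\mu^2+\varepsilon^{30}\mu^{-2s-2}.
$$
Since $\mathcal L$ is skew-adjoint, it follows that
$$
\sup_t\|U_\mu\|_2^2\lesssim\|U_\mu(0)\|_2^2+\mathcal D. \tag{6.5}
$$

For the second part of $N_\mu$, use the weight $\mathcal G(t,x)=\int_{-\infty}^{x+y}\rho(t,x')\,dx'$. By (6.1),
$$
|\mathcal G|\lessapprox\varepsilon^2,\qquad \mathcal G_t=-Z_0^y-J^y+\int_{-\infty}^{x+y}R .
$$
We have
$$
\frac d{dt}\int\mathcal G|W|^2=\int\mathcal G_t|W|^2+\langle[\mathcal L,\mathcal G]W,W\rangle+2\operatorname{Re}\int\mathcal G\,\overline W\,(\partial_t+\mathcal L)W. \tag{6.6}
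$$

The transport part of the commutator is multiplication by $V\rho^y$. For the dispersive part, both $W$ and $\alpha W$ have frequencies comparable to $\mu$. We may therefore replace $\Lambda$ by a smooth localization to those frequencies. Its kernel $k$ satisfies $\int|x\,k(x)|\,dx\lesssim\mu^{-1/2}$. Using $\mathcal G_x=\rho^y$ and (6.2), we obtain
$$
\int_0^T|\langle[\mathcal L,\mathcal G]W,W\rangle|\,dt\lesssim(\varepsilon+\mu^{-1/2})\lambda^{1/16}\,\varepsilon\tilde N_\mu^2\lesssim\lambda^{-1/16}\varepsilon\tilde N_\mu^2 .
$$

After integrating (6.6), the boundary terms and the terms containing $R$, $J$ or $(\partial_t+\mathcal L)W$ are $\lessapprox\varepsilon^2(\tilde N_\mu^2+\mathcal D)$. Hence
$$
\varepsilon^{-1}\iint Z_0^y|W|^2\lesssim\lambda^{-1/16}\tilde N_\mu^2+\mathcal D .
$$
Replacing $Z_0$ by $Z$ and $W$ by $U_\mu$ costs $O(\mathcal D)$. Together with (6.5), this gives
$$
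N_\mu^2\lesssim\|U_\mu(0)\|_2^2+\lambda^{-1/16}\tilde N_\mu^2+\varepsilon^{30}\mu^{-2s-2}\qquad(\mu\ge\lambda^{1/4}). \tag{6.7}
$$

### 6.4. End of the proof

For $M\ge1$, set
$$
w(\mu)=\min\big(M,\ \mu^s,\ \mu^{2s}\lambda^{-s/2}\big).
$$
The ratios of $w$ at adjacent dyadic frequencies are bounded in terms of $s$ alone. By (2.3),
$$
N_\mu\lesssim\varepsilon\mu^{-s}(1+\varepsilon T)^{1/2}\lesssim\varepsilon^{-4}\mu^{-s}.
$$
Thus $\sum w(\mu)^2N_\mu^2$ is finite. Moreover, $w(\mu)N_\mu\lesssim\varepsilon^{96}$ when $\lambda^{1/4}/64\le\mu<\lambda^{1/4}$.

Multiply (6.7) by $w(\mu)^2$ and sum over $\mu\ge\lambda^{1/4}$. The terms with the factor $\lambda^{-1/16}$ are absorbed on the left, except for those just estimated. Letting $M\to\infty$ gives
$$
\sup_t\|1_{|D|>\lambda^{1/2}}U(t)\|_{H^s}\lesssim\|U(0)\|_{H^s}+\varepsilon^{15}. \tag{6.8}
$$

Finally, $U$ differs from $\eta+i\Lambda\varphi$ by $O(\varepsilon^2)$ in $H^s$, and from $u$ by $O(\varepsilon^2)$ in $H^{s-1/2}$. With (3.1), this gives $\|1_{|D|\le\lambda^{1/2}}(U-z)\|_{H^s}\lessapprox\varepsilon^2$. Combining (5.6) and (6.8), we conclude that
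$$
\sup_{[0,T]}\|(\eta,\psi)\|_s\lesssim\|(\eta,\psi)(0)\|_s+\lambda^{-1/4}\varepsilon .
$$
This proves Proposition 2, and hence Theorem 1. ∎
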